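\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[centering,margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mass}{mass}

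\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{claim}{Claim}

\begin{document}

\title{Subconvexity for automorphic periods on anisotropic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a power saving over the convexity bound for periods of automorphic forms along any non-normal connected subgroup of an anisotropic adjoint group. The bound holds for spectral parameters in generic directions, and is uniform in the form on the subgroup.

The same method bounds the central Rankin--Selberg values for definite $\mathrm{U}(n+1)\times\mathrm{U}(n)$ by $(\dim\pi_\infty)^{1-\delta}$ for all weights. This gives subconvex bounds in every rank in ranges where the conductor drops. Both results come from a polynomial bound for the mass of a Hecke eigenfunction near a hypersurface, which needs no hypothesis on stabilizers or on Hecke eigenvalues.
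\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $G$ be a connected reductive group which is anisotropic over $\Q$, so that $[G]=G(\Q)\backslash G(\A)$ is compact, and let $H$ be a connected $\Q$-subgroup. Given an automorphic form $\phi$ on $[G]$ of fixed level and an automorphic form $\psi$ on $[H]$ of norm $1$, consider the periods
\begin{equation}\label{eq:period}
\ell(g)=\int_{[H]}\phi(hg)\overline{\psi(h)}\,dh,\qquad g\in G(\R).
\end{equation}
For any compact $\Omega\subset G(\R)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:convexity}
\int_\Omega|\ell(g)|^2\,dg\ll\norm{\phi}^2 .
\end{equation}
We call \eqref{eq:convexity} the \emph{convexity bound} for periods. This kind of inequality underlies the estimates of Bernstein and Reznikov \cite{BR04}. When the period represents an $L$-value, improving on it is closely tied to the subconvexity problem.

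Power savings for periods have been obtained one family at a time. For toric and triple product periods on $\mathrm{GL}_2$ we mention the works of Bernstein--Reznikov \cite{BR10}, Venkatesh \cite{Ven10}, and Michel--Venkatesh \cite{MV10}. In higher rank, the pairs $\mathrm{U}(n)\subset\mathrm{U}(n+1)$ were treated by Nelson \cite{Nel23} in the spectral aspect, building on \cite{NV21}, by Marshall \cite{Mar23} in the depth aspect, and by Hu--Nelson \cite{HN23} in horizontal aspects. These three works combine the amplification method of Iwaniec--Sarnak \cite{IS95} with a volume bound which is specific to the pair.

The volume bound also restricts the parameters. Suppose that $\pi$ on $\mathrm{U}(n+1)$ and $\sigma$ on $\mathrm{U}(n)$ have archimedean parameters $a_i$ and $b_j$. Then \cite{Nel23} requires all the differences $a_i-b_j$ to have the same order of magnitude. When they do not, the conductor is said to \emph{drop}. Hu and Nelson \cite[\S1.4]{HN23} record as an open problem to prove any genuine subconvex bound for $\mathrm{GL}_3$ or higher in a case where the conductor drops.

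\begin{question}\label{question}
Can \eqref{eq:convexity} be improved by a power of the spectral parameter for a general pair $H\subset G$? Do subconvex bounds hold in higher rank in ranges where the conductor drops?
\end{question}

\subsection{Beyond the volume bound: mass near hypersurfaces}

We answer both parts of Question~\ref{question} affirmatively. The point is that a microlocalized vector contributes to \eqref{eq:period} only for $g$ near a real algebraic hypersurface. It therefore suffices to show that a Hecke eigenfunction has little mass near any hypersurface.

Statements of this kind go back to Rudnick and Sarnak \cite{RS94}. Polynomial bounds for tubes around orbits of centralizers were proved by Bourgain--Lindenstrauss \cite{BL03} and Silberman--Venkatesh \cite{SV19}. Shem-Tov and Silberman \cite{SS22,SS24} proved qualitative non-concentration on subvarieties whose stabilizers are small in the sense of Marshall \cite{Mar14}. The first non-tempered stabilizer was handled by de Faveri and Shem-Tov \cite{FS26}, for Pitale lifts on $\mathrm{SO}(1,4)$, by means of cancellation in an explicit polynomial in Hecke operators.

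Our hypersurfaces contain subvarieties with very large stabilizers, and we have no information on the Hecke eigenvalues. So we need a polynomial bound which allows every stabilizer and every eigenfunction. Most of the paper is spent proving it.

\subsection{Statement of results}

Fix a compact open subgroup $K=\prod_pK_p$ of $G(\A_f)$, and a finite set of primes $S$ outside of which $K_p=G(\Z_p)$ is hyperspecial. Implied constants may depend on all the data described as fixed, but never on the automorphic forms.

Write $\fg$ and $\fh$ for the real Lie algebras. Let $q$ be a homogeneous $H$-invariant polynomial on $\fh_\C^*$, viewed as a polynomial on $\fg_\C^*$ by restriction of linear forms. We represent infinitesimal characters by elements $\lambda$ of a fixed Cartan subspace of $\fg_\C^*$. Call $\lambda$ \emph{$q$-generic} if $q$ is not constant on the coadjoint orbit $G(\C)\lambda$. For a smooth vector $\phi$ we put $\norm{\nabla\phi}^2=\sum_Y\norm{Y\phi}^2$, where $Y$ runs over a basis of $\fg$.

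\begin{theorem}[Subconvexity for periods]\label{thm:periods}
Let $G$ be semisimple, adjoint, and anisotropic over $\Q$. Fix $H$, $q$, $\Omega$, and a closed cone $\cC$ whose non-zero elements are $q$-generic. There is $\delta>0$ with the following property. Let $\pi$ be an automorphic representation of $G$ with infinitesimal character $\lambda\in\cC$ of size $T=|\lambda|\ge1$. Then for every smooth $\phi\in\pi^K$, and every unit vector $\psi$ in any automorphic representation of $H$,
\[
\int_\Omega\Big|\int_{[H]}\phi(hg)\overline{\psi(h)}\,dh\Big|^2dg\ll T^{-\delta}\big(\norm{\phi}^2+T^{-2}\norm{\nabla\phi}^2\big).
\]
\end{theorem}

\begin{remark}
If $\fh$ is not an ideal, take for $q$ the quadratic form on $\fh_\C^*$ defined by the Killing form of $\fg$. It is not $G$-invariant, so its harmonic part is non-zero. By Kostant \cite{Kos63}, harmonic polynomials restrict injectively to regular orbits. Hence every regular $\lambda$ is $q$-generic. If $\fg_\C$ is simple and $\fh$ has non-zero center, one can take $q$ linear, and then every $\lambda\ne0$ is $q$-generic.
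\end{remark}

We turn to $L$-functions. Fix a CM extension $E/F$ and totally definite hermitian spaces $V_n\subset V_{n+1}$ of dimensions $n$ and $n+1$. Let $H\subset G$ be their unitary groups, viewed over $\Q$ by restriction of scalars. Let $\cF$ be the family of pairs $(\pi,\sigma)$ of everywhere tempered automorphic representations of $G$ and $H$ such that $\pi^K\ne0$, $\sigma^{K\cap H(\A_f)}\ne0$, and $\Hom_{H_v}(\pi_v,\sigma_v)\neq0$ for every place $v$ of $F$. We write $L(s,\pi\times\sigma)$ for the finite Rankin--Selberg $L$-function of the base changes of $\pi$ and $\sigma^\vee$.

At each real place $v$ the infinitesimal characters interlace:
\[
a_{v,1}>b_{v,1}>a_{v,2}>\dots>b_{v,n}>a_{v,n+1},\qquad a_{v,i}-b_{v,j}\in\tfrac12+\Z .
\]
The analytic conductor and the dimension of $\pi_\infty$ satisfy
\[
C(\pi\times\sigma)\asymp\prod_v\prod_{i,j}|a_{v,i}-b_{v,j}|^2,\qquad D:=\dim\pi_\infty\asymp\prod_v\prod_{i<j}(a_{v,i}-a_{v,j}).
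\]

\begin{theorem}[Subconvexity with dropping conductor]\label{thm:L}
There is $\delta>0$ such that every $(\pi,\sigma)\in\cF$ satisfies
\begin{equation}\label{eq:Lbound}
L(\tfrac12,\pi\times\sigma)\ll D^{1-\delta}.
\end{equation}
Moreover, there is $\eta>0$ such that
\[
L(\tfrac12,\pi\times\sigma)\ll C(\pi\times\sigma)^{1/4-\delta/8}
\]
whenever, for all $v$ and $j$,
\begin{equation}\label{eq:bulk}
\min(a_{v,j}-b_{v,j},\,b_{v,j}-a_{v,j+1})\ge D^{-\eta}(a_{v,j}-a_{v,j+1}).
\end{equation}
\end{theorem}

Condition \eqref{eq:bulk} places no restriction on $\pi_\infty$. For every $\pi_\infty$, it holds for all but a proportion $O(D^{-\eta})$ of the interlacing weights. In contrast, for definite groups the hypothesis of \cite{Nel23} forces all the gaps $a_j-a_{j+1}$ to be comparable.

For example, let $F=\Q$ and take the highest weights $(k,0,\dots,0)$ and $(\lfloor k/2\rfloor,0,\dots,0)$. Then $2n$ of the $n(n+1)$ differences $a_i-b_j$ have size $k$, and the others are bounded. The conductor is $\asymp k^{4n}$ instead of $k^{2n(n+1)}$, and Theorem~\ref{thm:L} improves on the convexity bound $k^n$.

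Both theorems follow from the next one. A \emph{Hecke eigenfunction} is an element of $L^2([G])^K$ which is an eigenvector of the spherical Hecke algebra at each $p\notin S$. Nothing is assumed at the archimedean place.

\begin{theorem}[Polynomial non-concentration]\label{thm:mass}
Let $G$ be connected, reductive, and anisotropic over $\Q$, with connected center. Fix a finite-dimensional normed space $U$ of regular functions on $G_\C$, and a compact set $\Omega_\A\subset G(\A)$. There is $\delta_0=\delta_0(G,U)>0$ such that
\[
\int_{\{g\in\Omega_\A\,:\,|f(g_\infty)|\le\eps\norm{f}\}}|\phi(g)|^2\,dg\ll\eps^{\delta_0}\norm{\phi}^2
\]
for every Hecke eigenfunction $\phi$, every non-zero $f\in U$, and every $\eps>0$.
\end{theorem}

We note two limitations. The exponents are not explicit, because one step of the proof is a compactness argument. Also, \eqref{eq:Lbound} is weaker than the convexity bound when $C(\pi\times\sigma)^{1/4}$ is much smaller than $D$. This can happen if some $b_{v,j}$ lies very near the end of a long gap.

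\subsection{Sketch of the proof}

\subsubsection{Leaving a subgroup at one prime}

Let $H$ now be any proper reductive subgroup. Our main local result, Proposition~\ref{prop:local}, concerns a Hecke eigenfunction with mass $1$ on the building of $H$ at a large prime $p$. It says that the mass off that building, but within bounded distance of it, is at least $p^{-\kappa}$. Here $\kappa>0$ is as small as we like.

If this failed, then restricting Hecke operators from $G$ to $H$, and evaluating them at a unitary Satake parameter, would be almost multiplicative. We let $p\to\infty$ and compare leading terms in the direction where the restriction grows fastest. This produces an exact identity between characters of two Levi subgroups. Such an identity contradicts either Weyl's character formula or the unitarity of the parameter.

\subsubsection{The double induction}

We linearize the problem, so that subvarieties become subspaces $\Sigma$ of a representation. Suppose that $\Sigma$ is almost preserved by $H$. The local result, applied at many primes, finds much more mass near the Hecke translates of $\Sigma$ than near $\Sigma$. It remains to control the overlaps of translates.

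As in \cite{SS22,SS24}, we separate transverse from parallel pairs. The induction on dimension also resembles the escape from subvarieties of \cite{EMO05}. Transverse translates overlap near a smaller subspace. Parallel translates are almost preserved by a larger algebra; the use of algebras generated by returns of small height comes from \cite{BL03,SV19}. We induct on both dimensions.

\section{Reduction to the bound for mass}

In this section we assume Theorem~\ref{thm:mass}. We use it in the following form. If $0\ne f\in U$ is left $H(\R)$-invariant, $\Omega\subset G(\R)$ is compact, and $\phi$ is a Hecke eigenfunction, then
\begin{equation}\label{eq:massH}
\int_{\{g\in\Omega\,:\,|f(g)|\le\eps\norm f\}}\int_{[H]}|\phi(hg)|^2\,dh\,dg\ll\eps^{\delta_0}\norm\phi^2 .
\end{equation}
Indeed, choose a compact $\Omega_H\subset H(\A)$ which surjects onto $[H]$. For each $h\in\Omega_H$, bound the integral over $g$ by Theorem~\ref{thm:mass} with $\Omega_\A=\Omega_H\Omega K$.

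\subsection{General periods}

We may assume that $T$ is large. Put $r=T^{-1/2}$ and $N=\dim\fg$. Fix a smooth function $b$ on $\fg$, supported in the unit ball, with $\norm b_2=1$. For a smooth function $u$ on $G(\R)$ or on $[G]$, and for $\tau\in\fg^*$, define
\[
\cW u(g,\tau)=(2\pi r)^{-N/2}\int_\fg u(g\exp X)\,b(X/r)\,e^{-i\tau(X)}\,dX .
\]
By Plancherel's formula,
\begin{equation}\label{eq:planch}
\int_{\fg^*}|\cW u(g,\tau)|^2d\tau=r^{-N}\int_\fg|u(g\exp X)|^2\,|b(X/r)|^2\,dX .
\end{equation}

\begin{lemma}[Symbols]\label{lem:symbol}
Fix a differential operator $\mathcal D$ of order $d\ge1$ on $G(\R)$, with principal symbol $s(g,\cdot)$ in the left-invariant frame. For $g$ in a fixed compact set $\Omega'$,
\[
\big|\cW(\mathcal Du)(g,\tau)-s(g,i\tau)\,\cW u(g,\tau)\big|\le\big(r|\tau|+r^{-1}\big)\big(|\tau|+r^{-1}\big)^{d-1}u^*(g,\tau).
\]
Here $\norm{u^*}_{L^2(\Omega'\times\fg^*)}\ll\norm u_{L^2(\Omega'')}$ for a fixed compact set $\Omega''$.
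\end{lemma}

\begin{proof}
Write $\mathcal D$ in the coordinate $X$ and integrate by parts. Its transpose takes $b(X/r)e^{-i\tau(X)}$ to $e^{-i\tau(X)}$ times
\[
s(g,i\tau)\,b(X/r)+\sum_{|\gamma|=d}r\,\tau^\gamma b_\gamma(X/r)+\sum_{|\gamma|<d}r^{|\gamma|-d}\tau^\gamma b_\gamma(X/r).
\]
The functions $b_\gamma$ are independent of $\tau$, uniformly bounded, and supported in the unit ball. Now apply \eqref{eq:planch} with each $b_\gamma$ in place of $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periods}]
Let $d=\deg q$. Let $U$ be the span of the constants and the functions $g\mapsto q(g\tau)$. The coordinates $F_i(\tau)$ of $g\mapsto q(g\tau)-q(\tau)$ in a basis of $U$ are homogeneous of degree $d$. Their common zero set $\mathcal N\subset\fg_\C^*$ is a closed $G$-stable cone.

The orbit of a $q$-generic $\lambda$ is closed and disjoint from $\mathcal N$. So some homogeneous $G$-invariant polynomial vanishes on $\mathcal N$ but not at $\lambda$. By compactness we may split $\cC$ into finitely many pieces, and assume that one such polynomial $I$, of degree $e$, satisfies $|I(\lambda)|\ge 2c_0T^e$ for a fixed $c_0>0$. By the Nullstellensatz, a power $I^m$ lies in the ideal generated by the $F_i$. Hence for $\eta>0$,
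\begin{equation}\label{eq:null}
|\tau|\le T^{1+\eta}\ \text{ and }\ |I(\tau)|\ge c_0T^e\quad\Longrightarrow\quad\max_i|F_i(\tau)|\gg T^{d-me\eta}.
\end{equation}
We fix $\eta$ so that $me\eta$ and $d\eta$ are at most $1/8$.

The function $\ell$ in \eqref{eq:period} satisfies two differential equations. The element of the center of the enveloping algebra which corresponds to $I$ has symbol $I(\tau)$, and it acts on $\ell$ by $I(\lambda)$. The symmetrization of $q$ is central in the enveloping algebra of $\fh$. Acting by differentiation on the left, it has symbol $q(g\tau)$. Since $\psi$ has an infinitesimal character, it acts on $\ell$ by some scalar $c$. Put $f_\tau(g)=q(ig\tau)-c$.

By \eqref{eq:planch}, for a slightly larger compact set $\Omega'$ we have
\[
\int_\Omega|\ell(g)|^2dg\le\int_{\Omega'}\int_{\fg^*}|\cW\ell(g,\tau)|^2\,d\tau\,dg .
\]
We divide the domain into four regions. On the first three we use Lemma~\ref{lem:symbol}, and then \eqref{eq:convexity} for $\phi$ and its derivatives.

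\begin{enumerate}
\item \emph{$|\tau|>T^{1+\eta}$.} Apply the lemma to a basis of $\fg$. The contribution is $\ll T^{-2-2\eta}\norm{\nabla\phi}^2+T^{-1}\norm\phi^2$.
\item \emph{$|\tau|\le T^{1+\eta}$ and $|I(\tau)|<c_0T^e$.} The first equation gives $|\cW\ell|\ll T^{-1/2+e\eta}\ell^*$. The contribution is $\ll T^{-3/4}\norm\phi^2$.
\item \emph{$|\tau|\le T^{1+\eta}$ and $|f_\tau(g)|>T^{d-1/4}$.} The second equation gives $|\cW\ell|\ll T^{-1/4+d\eta}\ell^*$. The contribution is $\ll T^{-1/4}\norm\phi^2$.
\end{enumerate}

On the remaining region, \eqref{eq:null} gives $\norm{f_\tau}\gg T^{d-1/8}$, whatever the value of $c$. So $|f_\tau(g)|\ll T^{-1/8}\norm{f_\tau}$ there. The function $\phi_\tau=\cW\phi(\cdot,\tau)$ is a Hecke eigenfunction, and
\[
|\cW\ell(g,\tau)|^2=\Big|\int_{[H]}\phi_\tau(hg)\overline{\psi(h)}\,dh\Big|^2\le\int_{[H]}|\phi_\tau(hg)|^2dh .
\]
Since $f_\tau$ is left $H(\R)$-invariant, \eqref{eq:massH} bounds the contribution by a constant times
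\[
T^{-\delta_0/8}\int_{\fg^*}\norm{\phi_\tau}^2d\tau=T^{-\delta_0/8}\norm\phi^2,
\]
where the equality is \eqref{eq:planch} integrated over $[G]$.
\end{proof}

\subsection{Central values}

Let $H\subset G$ be the definite unitary groups of Theorem~\ref{thm:L}. The group $G$ is anisotropic and has connected center. Enlarge $S$ so that all the data are unramified outside it. We use three known results.

\begin{enumerate}
\item[(a)] \emph{The Ichino--Ikeda formula} \cite[\S1.1.6]{BCZ22}. Let $\phi\in\pi$ and $\psi\in\sigma$ be factorizable unit vectors, spherical outside $S$. Up to a factor bounded above and below, $|\int_{[H]}\phi\overline\psi|^2$ equals
\[
\frac{L^S(\frac12,\pi\times\sigma)}{L^S(1,\pi,\Ad)L^S(1,\sigma,\Ad)}\prod_{v\mid S\infty}\int_{H_v}\ip{h\phi_v}{\phi_v}\overline{\ip{h\psi_v}{\psi_v}}\,dh .
\]
\item[(b)] \emph{Uniform test vectors} \cite[\S5]{Nel23}. For $(\pi,\sigma)\in\cF$ and $v\mid S$, there are unit vectors $\phi_v,\psi_v$ of bounded level for which the local integral is $\gg1$.
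\item[(c)] \emph{Bounds at the edge} \cite[proof of Corollary 1.2]{Nel23}. By temperedness, the local $L$-factors at $S$ are $O(1)$ at the center, and the adjoint values are bounded by an arbitrarily small power of their conductors. Those conductors involve only the differences $a_{v,i}-a_{v,j}$ and $b_{v,i}-b_{v,j}$, so they are $\ll D^{O(1)}$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:L}]
Fix the finite components of $\phi$ and $\psi$ as in (b), and shrink $K$ so that it fixes $\phi$. The representation $\sigma_\infty$ occurs once in $\pi_\infty$; let $\Pi$ be the orthogonal projection onto it. Take $\phi_\infty=w$ to be a highest weight unit vector, and let $\psi_\infty$ run over an orthonormal basis of $\sigma_\infty$. By (a), Schur orthogonality on $H(\R)$, and Bessel's inequality, for each $g\in G(\R)$ we have
\begin{equation}\label{eq:II}
\cL\,\frac{\norm{\Pi gw}^2}{\dim\sigma_\infty}\ll\int_{[H]}|\phi(hg)|^2dh ,
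\end{equation}
where $\cL$ is the ratio of $L$-values in (a). Schur orthogonality on $G(\R)$, with the probability measure, gives
\begin{equation}\label{eq:schur}
\int_{G(\R)}\norm{\Pi gw'}^2dg=\frac{\dim\sigma_\infty}{D}\norm{w'}^2\qquad(w'\in\pi_\infty).
\end{equation}

Choose the real place $v$ at which the highest weight $(k_1,\dots,k_{n+1})$ has the largest spread $T=k_1-k_{n+1}$. Then $D\ll(1+T)^{O(1)}$. Integrating \eqref{eq:II} gives $\cL\ll D$, so we may assume $T\ge1$.

Identify $H_v\subset G_v$ with the standard $\mathrm U(n)\subset\mathrm U(n+1)$, and let $E_{ij}$ be the matrix units. The operator $E_{n+1,n+1}$ commutes with $H(\R)$, so $\Pi E_{n+1,n+1}=c\,\Pi$ for a scalar $c$. Let $(g_1,\dots,g_{n+1})$ be the last row of $g_v$. Then $g^{-1}E_{n+1,n+1}g=\sum_{i,j}\overline{g_i}g_jE_{ij}$. Since $E_{ij}w=0$ for $i<j$, we obtain
\[
f(g)\,\Pi gw=-\sum_{i>j}\overline{g_i}g_j\,\Pi gE_{ij}w,\qquad f(g):=\sum_ik_i|g_i|^2-c .
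\]
For $i>j$ we have $\norm{E_{ij}w}^2=k_j-k_i\le T$. So \eqref{eq:schur} gives
\[
\int_{G(\R)}|f(g)|^2\norm{\Pi gw}^2dg\ll T\int_{G(\R)}\norm{\Pi gw}^2dg .
\]
Hence half of the last integral comes from a set on which $|f|\ll T^{1/2}$. The function $f$ is left $H(\R)$-invariant, lies in a fixed finite-dimensional space, and has norm $\gg T$. Integrating \eqref{eq:II} over that set and using \eqref{eq:massH}, we get $\cL/D\ll T^{-\delta_0/2}$. With (c), this proves \eqref{eq:Lbound}.

Finally, assume \eqref{eq:bulk}. Omitting $v$, we have
\[
a_i-b_j\ge D^{-\eta}(a_i-a_{j+1})\quad(i\le j),\qquad b_j-a_i\ge D^{-\eta}(a_j-a_i)\quad(i>j).
\]
Multiplying these gives $C(\pi\times\sigma)^{1/4}\gg D^{1-\delta/2}$ if $\eta$ is small enough. The second assertion follows, since $1-\delta\le(1-\delta/2)^2$.
\end{proof}

\section{Preliminaries}

\subsection{Split pairs}

A \emph{split pair} over $\Z_p$ consists of a split connected reductive group $G$ over $\Z_p$ and a closed split connected reductive subgroup $H$, with split maximal tori $A_H\subset A$. Let $\Lambda_H\subset\Lambda$ be their cocharacter lattices, and $\fa_H\subset\fa$ the real spans. Write $\Phi_H,\Phi$ for the root systems and $W_H,W$ for the Weyl groups. The \emph{type} of the pair consists of the two root data and the inclusion $\Lambda_H\subset\Lambda$.

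We put $G_p=G(\Q_p)$, $H_p=H(\Q_p)$, and $K_p=G(\Z_p)$. Fix a $W$-invariant inner product on $\fa$, and use it to identify $\fa$ with its dual. Every element of $W_H$ is the restriction to $\fa_H$ of an element of $W$.

Put $\rho(\lambda)=\frac14\sum_{\alpha\in\Phi}|\alpha(\lambda)|$, and define $\rho_H$ in the same way. On $\fa_H$ we have
\begin{equation}\label{eq:varrho}
\varrho(\mu):=\rho(\mu)-\rho_H(\mu)=\frac14\sum_\beta|\beta(\mu)|,
\end{equation}
where $\beta$ runs over the weights of $A_H$ on $\operatorname{Lie}G/\operatorname{Lie}H$, with multiplicity. The function $\varrho$ is convex and $W_H$-invariant.

\subsection{The Satake transform}

For $\lambda\in\Lambda$, let $\tau_\lambda$ be the Hecke operator
\[
\tau_\lambda F(g)=p^{-\rho(\lambda)}\sum_{y\in K_p\lambda(p)K_p/K_p}F(gy).
\]
Its adjoint is $\tau_{-\lambda}$. Let $P_\lambda\in\C[\Lambda]^W$ be its Satake transform. Let $\chi_\lambda$ be the character of the irreducible representation of the dual group with extremal weight $\lambda$. The formula of Lusztig and Kato \cite{Kat82} (see also \cite[\S4]{Gro98}) gives, for dominant $\lambda$,
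\begin{equation}\label{eq:kato}
P_\lambda=\chi_\lambda+p^{-1}\sum_{\mu<\lambda}c_{\lambda\mu}(p^{-1})\,\chi_\mu .
\end{equation}
Here $\mu$ is dominant, and the $c_{\lambda\mu}$ are polynomials independent of $p$. Superscripts, as in $P^H_\mu$ and $\chi^M_\lambda$, denote the same objects for other groups.

A system of Hecke eigenvalues is given by evaluation at some $z\in\Hom(\Lambda,\C^\times)$. If it comes from a unitary representation, then $|z^\lambda|\le p^{\rho(\lambda)}$. We need one finer consequence of unitarity.

\begin{lemma}[Unitary parameters]\label{lem:fpp}
Let $s\in\Hom(\Lambda_H,\C^\times)$ be the Satake parameter of an irreducible spherical unitary representation of $H_p$, chosen so that $\nu=\log_p|s|$ is dominant. Then $\nu$ vanishes on central cocharacters, and $\nu(\beta^\vee)\le1$ for every simple root $\beta$ of $H$.
\end{lemma}

This is the spherical case of the fundamental parallelepiped bound; see \cite{JLLM25} and the introduction of \cite{Ciu25}. We recall the standard proof in Appendix~\ref{app}.

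\subsection{Finite functions on a lattice}

Let $k$ be a field of characteristic zero. Call a function $\Lambda\to k$ \emph{finite} if its linear extension to $k[\Lambda]$ vanishes on an ideal of finite codimension. Finite functions form a vector space.

Fix positive roots. Weyl's character formula makes sense for every $\lambda\in\Lambda$, and defines an element $\widetilde\chi_\lambda\in\Z[\Lambda]^W$. It equals $\chi_\lambda$ if $\lambda$ is dominant. It is zero if $\alpha(\lambda)=-1$ for a simple root $\alpha$.

\begin{lemma}\label{lem:finite}
For each $z\in\Hom(\Lambda,k^\times)$, the function $\lambda\mapsto\widetilde\chi_\lambda(z)$ is finite. A finite function which vanishes at all lattice points of a non-empty open cone is zero.
\end{lemma}

\begin{proof}
The map $e^\lambda\mapsto\widetilde\chi_\lambda$ is linear over $k[\Lambda]^W$, and $k[\Lambda]$ is a finitely generated module over that ring. This gives the first claim. A finite-dimensional quotient of $k[\Lambda]$ is spanned by a finite subset of $\Lambda$, hence also by any translate of that subset. An open cone contains such a translate.
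\end{proof}

\section{Dispersion of mass at one prime}

For a split pair, put $B_p(R)=\bigcup_{|\lambda|\le R}K_p\lambda(p)K_p$. We integrate over $H_p\backslash G_p$ with respect to an invariant measure.

\begin{proposition}[Local dispersion]\label{prop:local}
Fix $\kappa>0$ and a type of split pair for which $G$ has connected center and $H\ne G$. There are $R$ and $p_0$ such that the following holds for every pair of this type over $\Z_p$ with $p>p_0$.

Let $(\sigma,\cE)$ be a separable unitary representation of $H_p$. Let $F:G_p/K_p\to\cE$ satisfy $F(hg)=\sigma(h)F(g)$. Suppose that $F$ is a Hecke eigenfunction with the eigenvalues of a unitary representation of $G_p$. Then
\[
\int_{H_p\backslash(H_pB_p(R)\smallsetminus H_pK_p)}\norm{F}^2\ \ge\ p^{-\kappa}\int_{H_p\backslash H_pK_p}\norm F^2 .
\]
\end{proposition}

The proof occupies this section. The set $G_p/K_p$ is countable, so we may decompose $\sigma$ and $F$ into direct integrals and assume that $\sigma$ is irreducible. We may also assume $F(1)\neq0$. Then $\sigma$ is spherical. Let $s$ be its Satake parameter, and let $z$ be the parameter of $F$.

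\subsection{Restricting Hecke operators to $H$}

Let $F_0$ and $F_1$ be the restrictions of $F$ to $H_pK_p$ and to $H_pB_p(R)\smallsetminus H_pK_p$, extended by zero. Normalize $\norm{F_0}=1$. Define a linear form $m$ on $\C[\Lambda]^W$ by $m(P_\lambda)=\ip{\tau_\lambda F_0}{F_0}$. As in \cite{Mar14}, the Cartan decomposition of $H_p$ describes the intersection of $H_p$ with $K_p\lambda(p)K_p$. It gives
\begin{equation}\label{eq:moments}
m(P_\lambda)=\sum_{\mu\in(W\lambda\cap\Lambda_H)/W_H}p^{-\varrho(\mu)}P^H_\mu(s).
\end{equation}
If $|\lambda|\le R$, then $\tau_{-\lambda}F_0$ is supported in $H_pB_p(R)$. Therefore
\[
P_\lambda(z)=\ip{\tau_\lambda F}{F_0}=m(P_\lambda)+\ip{F_1}{\tau_{-\lambda}F_0},
\]
and so
\begin{equation}\label{eq:CS}
|P_\lambda(z)-m(P_\lambda)|\le\norm{F_1}\,m(P_\lambda P_{-\lambda})^{1/2}.
\end{equation}

\subsection{Passing to a valued field}

Suppose that the proposition is false. Then there is a sequence of such data with $p_j\to\infty$, $R_j\to\infty$, and $\norm{F_1}^2<p_j^{-\kappa}$. We record orders of magnitude using Robinson's asymptotic field.

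Fix a non-principal ultrafilter. For a complex sequence $y=(y_j)$ with $|y_j|\le p_j^{O(1)}$, let $\deg y\in[-\infty,\infty)$ be the limit of $\log|y_j|/\log p_j$ along the ultrafilter. The quotient of the ring of these sequences by those of degree $-\infty$ is a field $\KK$, and $-\deg$ is a non-archimedean valuation on it. Its residue field $k$ contains $\C$. We write $p$ for the class of $(p_j)$; the power $p^t$ has degree $t$ for each $t\in\R$.

Our data define $z\in\Hom(\Lambda,\KK^\times)$, $s\in\Hom(\Lambda_H,\KK^\times)$, and a $\KK$-linear form $m$, for which \eqref{eq:kato} and \eqref{eq:moments} hold. Define linear forms $\xi$ on $\fa$ and $\nu$ on $\fa_H$ by $\xi(\lambda)=\deg z^\lambda$ and $\nu(\mu)=\deg s^\mu$.

The function $\Theta=\nu-\varrho$ on $\fa_H$ is concave and positively homogeneous. Let $x\in\fa_H$ be the unique point at which $\Theta(\mu)-\frac12|\mu|^2$ is maximal. We have $\Theta(x+t\mu)\ge\Theta(x)+t\Theta(\mu)$ for $t\ge0$. Comparing $x$ with the points $x+t\mu$, and with its own multiples, we find
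\begin{equation}\label{eq:x}
\Theta(\mu)\le\ip x\mu\quad(\mu\in\fa_H),\qquad\Theta(x)=|x|^2 .
\end{equation}

By \eqref{eq:kato}, $\deg P^H_\mu(s)\le\max_{w\in W_H}\nu(w\mu)$. So \eqref{eq:moments} and \eqref{eq:x} give $\deg m(P_\lambda)\le|x||\lambda|$. The product $P_\lambda P_{-\lambda}$ is a combination of the $P_\mu$ with $|\mu|\le2|\lambda|$, with coefficients of degree at most $0$. Hence \eqref{eq:CS} gives
\begin{equation}\label{eq:approx}
\deg\big(P_\lambda(z)-m(P_\lambda)\big)\le|x||\lambda|-\kappa/2\qquad\text{for all }\lambda\in\Lambda .
\end{equation}

In particular $\deg P_\lambda(z)\le|x||\lambda|$ for all $\lambda$. It follows that the $i$-th elementary symmetric function of the numbers $z^{w\lambda}$, $w\in W$, has degree at most $i|x||\lambda|$. By the Newton polygon, $\xi(\lambda)\le|x||\lambda|$. Thus
\begin{equation}\label{eq:xi}
|\xi|\le|x| .
\end{equation}

\subsection{Comparing leading terms}

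Let $M\subset G$ be the Levi subgroup with roots $\Phi_M=\{\alpha\in\Phi:\alpha(x)=0\}$. Its Weyl group $W_M$ is the stabilizer of $x$. Let $L\subset H$ be the Levi subgroup whose Weyl group $W_L$ is the stabilizer of $\nu$ in $W_H$. By uniqueness, $W_L$ fixes $x$. So its elements are restrictions of elements of $W_M$.

The directional derivative of $\varrho$ at $x$ is
\begin{equation}\label{eq:derivative}
\varrho'(\mu)=\frac14\sum_{\beta(x)\ne0}\operatorname{sgn}(\beta(x))\,\beta(\mu)+\frac14\sum_{\beta(x)=0}|\beta(\mu)| .
\end{equation}
By \eqref{eq:x} we have $\nu(\mu)-\varrho'(\mu)\le\ip x\mu$ on $\fa_H$. Let $\cC$ be the closed convex cone on which equality holds. Finally, let $\bar z^\lambda$ and $\bar s^\mu$ be the residues in $k^\times$ of $z^\lambda p^{-\xi(\lambda)}$ and $s^\mu p^{-\nu(\mu)}$.

\begin{lemma}[Character identity]\label{lem:identity}
After replacing $z$ by a Weyl translate, we have $\xi=x$, and for every $\lambda\in\Lambda$,
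\begin{equation}\label{eq:identity}
\chi^M_\lambda(\bar z)=\sum_{\mu\in(W_M\lambda\cap\Lambda_H\cap\cC)/W_L}\chi^L_\mu(\bar s).
\end{equation}
\end{lemma}

\begin{proof}
Choose positive roots for which $x$ is dominant, and translate $z$ so that $\xi$ is dominant.

The $W_M$-fixed vectors in $\fa_H$ form a rational subspace containing $x$. For large $t$, choose a point $\eta\in\Lambda_H$ of this subspace with $\eta=tx+O(1)$. If $x=0$, take $\eta=0$. Every weight $\beta$ which vanishes at $x$ vanishes on the whole subspace. So the restriction of $\Theta-\ip x\cdot$ to the subspace is linear near $x$. By \eqref{eq:x} it vanishes near $x$. Hence $\Theta(\eta)=\ip x\eta$, and for fixed $\mu$ and large $t$,
\begin{equation}\label{eq:shift}
\varrho(\eta+\mu)=\varrho(\eta)+\varrho'(\mu).
\end{equation}

We may assume that $\lambda$ is $M$-dominant. Put $\lambda'=\eta+\lambda$. For large $t$ it is dominant, and $|x||\lambda'|=\ip x{\lambda'}+o(1)$. Write $\equiv$ for equality up to terms of degree less than $\ip x{\lambda'}$. Then \eqref{eq:approx} gives $P_{\lambda'}(z)\equiv m(P_{\lambda'})$ for large $t$.

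In \eqref{eq:moments}, represent each $W_H$-orbit by a point $\mu'$ at which $\nu$ is maximal. This point is unique up to $W_L$. Its term has degree at most
\[
\Theta(\mu')\le\ip x{\mu'}\le\ip x{\lambda'}.
\]
The second inequality is an equality exactly when $\mu'\in W_M\lambda'$, that is, when $\mu'=\eta+\mu$ with $\mu\in W_M\lambda$. By \eqref{eq:shift}, the first is then an equality exactly when $\mu\in\cC$. Conversely, every such $\mu'\in\Lambda_H$ maximizes $\Theta$, hence $\nu$, on its $W_H$-orbit.

The weights of $\chi^H_{\mu'}$ on which $\nu$ is maximal make up $\chi^L_{\mu'}$. Since $W_L$ fixes $\eta$, formula \eqref{eq:kato} now gives
\begin{equation}\label{eq:leading}
P_{\lambda'}(z)\equiv p^{-\varrho(\eta)}s^\eta\sum_{\mu\in(W_M\lambda\cap\Lambda_H\cap\cC)/W_L}p^{-\varrho'(\mu)}\chi^L_\mu(s).
\end{equation}

For $\lambda=0$ the sum equals $1$. So $\ip x\eta=\deg P_\eta(z)\le\ip\xi\eta$. Letting $t\to\infty$ gives $|x|^2\le\ip\xi x$, and then \eqref{eq:xi} forces $\xi=x$. Consequently $P_{\lambda'}(z)\equiv z^\eta\chi^M_\lambda(z)$. Divide \eqref{eq:leading} by the same relation for $\lambda=0$, multiply by $p^{-\ip x\lambda}$, and take residues. This gives \eqref{eq:identity}.
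\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}

We show that \eqref{eq:identity} is impossible. The finite function $\lambda\mapsto\widetilde\chi^M_\lambda(\bar z)$ equals $1$ at $\lambda=0$. By Lemma~\ref{lem:finite}, it does not vanish on any open cone. So \eqref{eq:identity} shows that $\cC$ is not contained in a hyperplane of $\fa$. Thus $\cC$ has non-empty interior in $\fa$. In particular $A_H=A$, and $\Phi_H\subsetneq\Phi$.

On $\cC$ the function $\varrho'$ agrees with the linear form $\nu-x$. By \eqref{eq:derivative}, $\cC$ is therefore a closed chamber for the hyperplanes of the roots in $\Phi_M\smallsetminus\Phi_H$. Choose new positive roots $\Phi^+$ so that $x$ is dominant and the $M$-dominant chamber lies in $\cC$. Let $\Delta$, $\Delta_M$, $\Delta_H$ be the simple roots of $\Phi^+$, $\Phi^+\cap\Phi_M$, $\Phi^+\cap\Phi_H$. Let $\rho^+$ and $\rho_H^+$ be the half-sums of $\Phi^+$ and $\Phi^+\cap\Phi_H$. Then $\nu=x+\rho^+-\rho_H^+$, and so
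\begin{equation}\label{eq:gap}
\nu(\beta^\vee)=\ip x{\beta^\vee}+\big(\rho^+(\beta^\vee)-1\big)\qquad(\beta\in\Delta_H).
\end{equation}
Both terms are non-negative. The first vanishes only for $\beta\in\Phi_M$. The second is an integer, and vanishes only for $\beta\in\Delta$. Hence $\nu$ is $H$-dominant, and $L$ has simple roots $\Delta_M\cap\Phi_H$.

\medskip
\noindent\textbf{Case 1:} $\Phi_M\not\subset\Phi_H$.

The set $\Phi_H$ is stable under its own reflections, so some $\alpha\in\Delta_M$ is not in $\Phi_H$.

Any chamber of $\Phi_M$ inside $\cC$ is reached from the dominant chamber by crossing only walls of roots in $\Phi_H$. The walls of the translate of the dominant chamber by $w\in W_L$ correspond to the roots $w\gamma$ with $\gamma\in\Delta_M$. If $w\gamma\in\Phi_H$, then $\gamma\in\Delta_M\cap\Phi_H$. By induction, $\cC$ is the union of the $W_L$-translates of the dominant chamber.

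So for strictly $M$-dominant $\lambda$, the identity \eqref{eq:identity} reads $\chi^M_\lambda(\bar z)=\chi^L_\lambda(\bar s)$. By Lemma~\ref{lem:finite},
\[
\widetilde\chi^M_\lambda(\bar z)=\widetilde\chi^L_\lambda(\bar s)\qquad\text{for all }\lambda\in\Lambda .
\]
Since $G$ has connected center, there is $\lambda\in\Lambda$ with $\alpha(\lambda)=-1$ on which the other simple roots vanish. For this $\lambda$ the left side is $0$. The right side is $\bar s^\lambda\ne0$, which is a contradiction.

\medskip
\noindent\textbf{Case 2:} $\Phi_M\subset\Phi_H$.

The form $\nu$ is dominant, and it is the limit of the forms $\log_{p_j}|s_j|$. Passing to the dominant Weyl translate is continuous. So $\nu$ satisfies the conclusions of Lemma~\ref{lem:fpp}.

Suppose that some $\beta\in\Delta_H$ is not in $\Delta$. Then $\beta\notin\Phi_M$, since otherwise $\beta$ would be a sum of at least two roots from $\Delta_M\subset\Phi_H$. Now \eqref{eq:gap} gives $\nu(\beta^\vee)>1$, which is a contradiction.

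Hence $\Delta_H\subsetneq\Delta$. Let $\omega$ be the fundamental coweight, in the span of the coroots, of a root in $\Delta\smallsetminus\Delta_H$. It is central for $H$. But $\nu(\omega)=\ip x\omega+\rho^+(\omega)>0$. This last contradiction proves the proposition. \qed

\section{Approximate stabilizers and good primes}

From now on $G$ is as in Theorem~\ref{thm:mass}. Fix a representation $V$ of $G$ over $\Q$, with a lattice and a Euclidean norm. We use the same letter for an element of $G$ and for its image in $\End(V)$. Let $\cA_G\subset\End(V)$ be the $\Q$-span of $G(\Q)$. Since $G(\Q)$ is Zariski dense, $\cA_G\otimes\R$ contains $G(\R)$.

The \emph{height} of a $\Q$-subspace $\cB\subset\End(V)$ is $\prod_v|\omega|_v$, where $\omega$ is a Pl\"ucker vector for $\cB$. Throughout, $Q\ge2$. There are $Q^{O(1)}$ subspaces of height at most $Q$, and each has a basis of integral matrices of norm $\ll Q$.

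\subsection{Almost invariant subspaces}

\begin{definition}
We say that $\cB$ \emph{$\eps$-preserves} a subspace $\Sigma\subset V_\R$ if $\dist(bw,\Sigma)\le\eps|b||w|$ for all $b\in\cB\otimes\R$ and $w\in\Sigma$.
\end{definition}

\begin{lemma}[Generated algebras]\label{lem:algebra}
Suppose that $\cB_1$ and $\cB_2$ have height at most $Q$ and $\eps$-preserve $\Sigma$. Then the unital algebra they generate has height at most $Q^{O(1)}$, and it $Q^{O(1)}\eps$-preserves $\Sigma$.
\end{lemma}

\begin{proof}
Take small integral bases of $\cB_1$ and $\cB_2$. The algebra has a basis consisting of words of bounded length in them. Each word is integral, has norm at most $Q^{O(1)}$, and takes unit vectors of $\Sigma$ to within $Q^{O(1)}\eps$ of $\Sigma$. By Cramer's rule, an element of norm $1$ has coordinates at most $Q^{O(1)}$ in this basis.
\end{proof}

\subsection{Good primes}

Let $\cA\subsetneq\cA_G$ be a unital $\Q$-subalgebra, and put $H=\{g\in G:g\in\cA\}$. This is a proper $\Q$-subgroup, possibly disconnected. It is the stabilizer of the subspace $\cA$ under right multiplication.

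Since $G$ is anisotropic, it contains no non-trivial unipotent $\Q$-subgroup or split torus. So $H^\circ$ is reductive, $[H]$ is compact, and every $\Q$-character of $H$ has finite order.

\begin{definition}[Good primes]
A prime $p\notin S$ is \emph{good} for $H$ if $(G,H^\circ)$ extends to a split pair over $\Z_p$ with $G(\Z_p)=K_p$, and $H(\Q_p)=H^\circ(\Q_p)\,(H(\Q_p)\cap K_p)$.
\end{definition}

As in \cite[\S5]{FS26}, we find good primes by requiring that an element conjugating $H$ to a standard subgroup be $p$-integral. Here the count must be uniform in $H$.

\begin{lemma}[Many good primes]\label{lem:primes}
There are $c,C_0>0$ and a finite list of types, depending only on $G$ and $V$, with the following property. Suppose that $\cA$ has height at most $Q$, and that $X\ge Q^{C_0}$ is sufficiently large. Then at least $X^c$ primes $p\le X$ are good for $H$, with type in the list.
\end{lemma}

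\begin{proof}
Richardson \cite{Ric72} proved the following in characteristic zero. If an algebraic group acts on an irreducible variety, then the maximal reductive subgroups of the stabilizers are conjugate on a dense open set. Apply this, with Noetherian induction, to the Grassmannians of $\End(V)$. It follows that $H$ is $G(\overline\Q)$-conjugate to one of finitely many reductive subgroups $H_i$.

Choose a number field $E_0$ over which $G$ and the $H_i^\circ$ are defined and split, with compatible tori, and over which each component of each $H_i$ has a point. At all but finitely many primes of $E_0$, the groups $(G,H_i^\circ)$ extend to split pairs of a fixed type, and the chosen points are integral.

Suppose that $H$ is conjugate to $H_i$. Then $gH_ig^{-1}=H$ holds exactly when $g$ conjugates the linear span of $H_i$ into $\cA$. This is a solvable system of boundedly many equations of bounded degree, with coefficients of height at most $Q^{O(1)}$. By setting coordinates equal to suitable bounded integers, we may arrange that it has an isolated solution. By the arithmetic B\'ezout inequality \cite[\S2]{KPS01}, this solution $g$ has bounded degree and height at most $Q^{O(1)}$.

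Thus $E_0(g)$ is generated by a root of a monic irreducible $f\in\Z[t]$, of degree $d\ll1$ and with coefficients at most $Q^{O(1)}$. Discard the $O(\log Q)$ primes which divide the discriminant of $f$ or the denominators of $g^{\pm1}$, or which lie in the fixed exceptional set. Let $p$ be any other prime dividing a value of $f$. By Hensel's lemma $E_0(g)$ embeds in $\Q_p$, and then $g\in K_p$. So $p$ is good.

We count these primes by Chebyshev's argument. Let $y$ be an integer exceeding a large power of $Q$. Let $\cP$ be the set of primes dividing $\prod_{y<n\le2y}f(n)$. Each factor lies between $y/2$ and $(4y)^d$. If $p^j\mid f(n)$, then $n$ is within $p^{-j/d}$ of a root of $f$ in $\overline\Q_p$. This happens for at most $d(yp^{-\lceil j/d\rceil}+1)$ of our values of $n$. Taking logarithms of the product gives
\[
y\log y\ll y\sum_{p\in\cP}\frac{\log p}p+|\cP|\log y\ll y\log(2|\cP|)+|\cP|\log y .
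\]
So $|\cP|$ exceeds a fixed positive power of $y$. Take $y=\lfloor X^{1/d}/4\rfloor$.
\end{proof}

\section{Proof of Theorem~\ref{thm:mass}}

We may enlarge $U$ so that it is defined over $\Q$ and stable under left translation. Passing to the real or imaginary part, we may assume that $f$ is real. Let $V$ be the dual of $U$, and let $v_0\in V$ be evaluation at the identity. Then $\cA_Gv_0=V$. For a Euclidean norm we have $|f(g)|=\norm f\dist(gv_0,\Sigma)$, where $\Sigma\subset V_\R$ is the kernel of $f$.

Enlarging $S$ and $\Omega_\A$, we assume that $\Omega_\A$ surjects onto $[G]$ and is a product of $\prod_{p\notin S}K_p$ with a compact set. We also assume that $K_p$ preserves the lattice of $V$ for $p\notin S$. Normalize $\norm\phi=1$. For a subspace $\Sigma\subset V_\R$ put
\[
Z(\Sigma,\eps)=\{g\in\Omega_\A:\dist(g_\infty v_0,\Sigma)\le\eps\},\qquad\mass(\Sigma,\eps)=\int_{Z(\Sigma,\eps)}|\phi|^2 .
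\]
The scalars preserve every subspace. So the theorem is the case $a=1$ of the following statement.

\begin{claim}
Let $0\le k<\dim V$ and $1\le a\le\dim\cA_G$. There are $B,\delta>0$ with the following property. Suppose that $\dim\Sigma=k$, and that $\Sigma$ is $\eps$-preserved by a unital $\Q$-subalgebra $\cA\subset\cA_G$ of dimension at least $a$ and height at most $Q$. Then
\[
\mass(\Sigma,\eps)\ll Q^B\eps^\delta .
\]
\end{claim}

We induct upwards on $k$, and for each $k$ downwards on $a$. Since the mass is always $O(1)$, we may assume that $\eps$ is small.

If $k=0$, then $Z(\Sigma,\eps)$ is empty. The same holds if $\cA=\cA_G$. Indeed, for $g\in Z(\Sigma,\eps)$ every unit vector of $V_\R$ has the form $bg_\infty v_0$ with $b\in\cA_G\otimes\R$ bounded. It would therefore lie within $O(\eps)$ of the proper subspace $\Sigma$.

So assume $k\ge1$ and $\dim\cA=a<\dim\cA_G$. Let $H$ be the group attached to $\cA$, and write $Z=Z(\Sigma,\eps)$.

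\subsection{Spreading the mass}

Take $c$ and $C_0$ from Lemma~\ref{lem:primes}. Apply Proposition~\ref{prop:local} with $\kappa=c/2$ to the finitely many types, and let $R$ and $p_0$ be the largest resulting constants. Let $X\ge Q^{C_0}$ be large. Let $\cP$ be the set of primes $p_0<p\le X$ given by Lemma~\ref{lem:primes}, so that $|\cP|\gg X^c$.

For $p\in\cP$, write $H_p=H(\Q_p)$ and $Z=Z^p\times K_p$. Define
\[
Y_0=H(\A)Z,\qquad Y_p=H(\A)\big(Z^p\times(B_p(R)\smallsetminus H_pK_p)\big).
\]
Looking at the component at $p$, we see that these sets are pairwise disjoint.

Let $\cE=L^2\big(H(\Q)\backslash(H(\A^p)Z^p\times H_p)\big)$, formed with the Haar measures of $G(\A^p)$ and $H_p$. The group $H_p$ acts unitarily on $\cE$ by right translation. For $g\in G(\Q_p)$ define $F(g)(y,h)=\phi(y,hg)$. Since $[H]$ is compact, $F(g)\in\cE$. The function $F$ is $H_p$-equivariant and has the same Hecke eigenvalues at $p$ as $\phi$.

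Apply Proposition~\ref{prop:local} to $H^\circ(\Q_p)$. As $p$ is good, replacing $H^\circ(\Q_p)$ by $H_p$ divides both sides of the inequality by the same index. By Fubini's theorem we obtain
\[
\int_{H(\Q)\backslash Y_p}|\phi|^2\ge p^{-c/2}\int_{H(\Q)\backslash Y_0}|\phi|^2\gg X^{-c/2}\mass(\Sigma,\eps).
\]
The last step uses that $\Omega_\A\to[G]$ has fibers of bounded size. Put $Y=\bigcup_{p\in\cP}Y_p$. Summing over $p$ and folding onto $[G]$ gives
\begin{equation}\label{eq:fold}
X^{c/2}\mass(\Sigma,\eps)\ll\int_{[G]}|\phi(y)|^2\cdot\#\{\gamma\in H(\Q)\backslash G(\Q):\gamma y\in Y\}\,dy .
\end{equation}

\subsection{The Hecke translates}

Let $\Gamma$ be a set of representatives for the cosets $H(\Q)\gamma$ such that $\gamma\Omega_\A$ meets $Y$. For $\gamma\in\Gamma$ put $Z_\gamma=\Omega_\A\cap\gamma^{-1}Y$.

If $y\in Z_\gamma$, then $\gamma y=hz$ with $h\in H(\A)$ and $z\in Z^p\times B_p(R)$ for some $p\in\cP$. Thus $\gamma=hu^{-1}$, where $u=yz^{-1}$. The operators $u^{\pm1}$ on $V$ have norm $O(1)$ at $\infty$ and at $S$, norm at most $X^{O(1)}$ at $p$, and norm $1$ elsewhere. Fix one such $u=u_\gamma$ for each $\gamma$.

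The group $H$ acts on the Pl\"ucker vector of $\cA$, from either side, through characters of finite order. So $h$ does not change any of its local norms. Hence, for $\gamma,\gamma'\in\Gamma$, the rational subspaces
\begin{equation}\label{eq:heights}
\cA\gamma\quad\text{and}\quad\gamma^{-1}\cA\gamma'\quad\text{have height at most }(QX)^{O(1)} .
\end{equation}
The subspace $\cA\gamma$ determines the coset $H(\Q)\gamma$. Therefore $|\Gamma|\le(QX)^{O(1)}$.

Put $\Sigma_\gamma=u_{\gamma,\infty}\Sigma$. A different $y\in Z_\gamma$ changes $u_\infty$ on the right by a bounded element of $H(\R)$, and such an element moves $\Sigma$ by $O(\eps)$. Since $y_\infty v_0=u_\infty z_\infty v_0$, we conclude that
\begin{equation}\label{eq:tube}
Z_\gamma\subset Z(\Sigma_\gamma,O(\eps)).
\end{equation}
A count $N$ satisfies $N\le1+N(N-1)$. So \eqref{eq:fold} gives
\begin{equation}\label{eq:overlap}
X^{c/2}\mass(\Sigma,\eps)\ll1+\sum_{\gamma\ne\gamma'\in\Gamma}\int_{Z_\gamma\cap Z_{\gamma'}}|\phi|^2 .
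\end{equation}

\subsection{Transverse and parallel pairs}

Fix $\gamma\ne\gamma'$. Let $\vartheta$ be the norm of the orthogonal projection from $\Sigma_\gamma$ to $\Sigma_{\gamma'}^\perp$.

\medskip
\noindent\textbf{Case 1:} $\vartheta\ge\eps^{1/2}$.

Let $w_1\in\Sigma_\gamma$ be a unit singular vector at which this norm is attained. Every $w\in\Sigma_\gamma$ satisfies $\vartheta|\ip w{w_1}|\le\dist(w,\Sigma_{\gamma'})$. So \eqref{eq:tube} gives
\[
Z_\gamma\cap Z_{\gamma'}\subset Z\big(\Sigma_\gamma\cap w_1^\perp,O(\eps^{1/2})\big).
\]
This subspace has dimension $k-1$, and we apply the claim for $(k-1,1)$.

\medskip
\noindent\textbf{Case 2:} $\vartheta<\eps^{1/2}$.

Consider $\cB_1=\gamma^{-1}\cA\gamma$ and $\cB_2=\gamma^{-1}\cA\gamma'$. These are subspaces of $\cA_G$ of dimension $a$. They are distinct, because $\cA\gamma\ne\cA\gamma'$. Over $\R$ they equal
\[
u_{\gamma,\infty}(\cA\otimes\R)\,u_{\gamma,\infty}^{-1}\qquad\text{and}\qquad u_{\gamma,\infty}(\cA\otimes\R)\,u_{\gamma',\infty}^{-1}.
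\]
Up to errors $O(\eps)$, the first preserves $\Sigma_\gamma$ and the second maps $\Sigma_{\gamma'}$ into $\Sigma_\gamma$. As $\vartheta<\eps^{1/2}$, both $O(\eps^{1/2})$-preserve $\Sigma_\gamma$.

The algebra they generate has dimension at least $a+1$. By \eqref{eq:heights} and Lemma~\ref{lem:algebra}, it has height at most $(QX)^{O(1)}$, and it $(QX)^{O(1)}\eps^{1/2}$-preserves $\Sigma_\gamma$. In view of \eqref{eq:tube}, we apply the claim for $(k,a+1)$ to $\Sigma_\gamma$.

\medskip
In both cases the integral over $Z_\gamma\cap Z_{\gamma'}$ is $\ll(QX)^{O(1)}\eps^{\delta_1}$, for a fixed $\delta_1>0$. Inserting this in \eqref{eq:overlap}, we obtain a fixed $C_1>0$ such that
\[
\mass(\Sigma,\eps)\ll X^{-c/2}\big(1+(QX)^{C_1}\eps^{\delta_1}\big).
\]
Take $X=Q^{C_0}\eps^{-\delta_1/C_1}$. This proves the claim with $B=C_1(1+C_0)$ and $\delta=c\delta_1/(2C_1)$, and completes the proof of Theorem~\ref{thm:mass}. \qed

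\appendix

\section{Parameters of spherical unitary representations}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:fpp}]
The first assertion holds because the central character is unitary. For the second, suppose that the set $J$ of simple roots $\beta$ with $\nu(\beta^\vee)>1$ is non-empty. Let $\varpi$ be the sum of the corresponding fundamental weights. For $t\ge0$, let $\sigma_t$ be the irreducible spherical representation with parameter $s_t=s\,p^{t\varpi}$.

Since $\sigma_0$ is hermitian, $w\bar s^{-1}=s$ for some $w\in W_H$, where the bar now denotes complex conjugation. Then $w\nu=-\nu$. So $-w_0\nu=\nu$ for the longest element $w_0$, and $w=w_0w'$ with $w'$ fixing $\nu$. Both $-w_0$ and $w'$ fix $\varpi$. Hence $w\bar s_t^{-1}=s_t$, and every $\sigma_t$ is hermitian.

The forms $\nu+t\varpi$ all have the same centralizer. So the $\sigma_t$ are the Langlands quotients of standard modules induced from twists of a single tempered representation. Factor the long intertwining operator through the Levi subgroup whose simple roots lie outside $J$. In the compact picture the first factor does not depend on $t$, since $p^{t\varpi}$ extends to a character of that Levi subgroup.

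The second factor is the restriction of a product of rank one operators between principal series, attached to the positive roots $\gamma$ outside the Levi subgroup. Each of these is invertible, because $|s_t(\gamma^\vee)|>p$. So the kernel of the long operator is independent of $t$.

Thus the $\sigma_t$ form a continuous family of irreducible representations on one admissible $H(\Z_p)$-module. Normalize their invariant hermitian forms on the spherical vector. These forms are non-degenerate and vary continuously, so their signature on each isotypic component is constant. Hence $\sigma_t$ is unitary for all $t\ge0$. For large $t$ this contradicts the bound $|s_t^\mu|\le p^{\rho_H(\mu)}$.
\end{proof}

\end{document}
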